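\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\real}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\Om}{\Omega}

\begin{document}

\title{\bf The blow-off law for the stationary Prandtl equation with uniform injection}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
When fluid is injected at a constant speed $V>0$ through a flat plate, the laminar boundary layer leaves the plate at a finite distance $x_*$, where the wall shear $\tau$ vanishes. This is known as \emph{blow-off}. The law usually quoted from the formal analysis of Catherall, Stewartson and Williams (1965) is that $\tau$ behaves like $(x_*-x)^2/\log^2(x_*-x)$. We prove that the actual law is
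$$
\tau(x)\sim e^{-2-\gamma}\,V^3\,(x_*-x)\,e^{-\sqrt{2|\log(x_*-x)|}},
$$
where $\gamma$ is Euler's constant. It holds for the classical problem starting at the leading edge and for inlet profiles with log-concave shear, and it depends neither on the inlet nor on the outer velocity. We also find the height to which the layer is lifted and prove its convergence to a free shear layer. The proof treats blow-off as a \emph{single point extinction} of the shear, and combines a sign condition on an auxiliary function with an integral relation for $\tau$.
\end{abstract}

\section{Introduction and results}\label{sec1}

We study the stationary Prandtl system on a porous flat plate,
\begin{equation}\label{eq1}
u\partial_xu+v\partial_yu=\partial_y^2u,\qquad \partial_xu+\partial_yv=0,\qquad (x,y)\in(0,X)\times(0,\infty),
\end{equation}
with the boundary conditions
\begin{equation}\label{eq2}
u(x,0)=0,\qquad v(x,0)=V,\qquad \lim_{y\to\infty}u(x,y)=U .
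\end{equation}
The outer velocity $U$ and the injection speed $V$ are positive constants. We call $(u,v)$ an \emph{attached solution} on $(0,X)$ if $u$, $\partial_xu$, $\partial_yu$, $\partial_y^2u$, $v$, $\partial_yv$ are continuous in $(0,X)\times[0,\infty)$, if $\partial_yu>0$ there, and if $u\to U$ and $\partial_yu\to0$ as $y\to\infty$, locally uniformly in $x$. Its \emph{wall shear} is
$$
\tau(x):=\partial_yu(x,0)>0 .
$$
At $x=0$ we impose one of the following two conditions.
\begin{itemize}
\item[(LE)] \emph{Leading edge:} $u(x,y)\to U$ as $x\to0$, for every $y>0$.
\item[(LC)] \emph{Log-concave shear:} $u$ and $\partial_yu$ are continuous up to $x=0$, their limits as $y\to\infty$ are uniform up to $x=0$, and $u(0,\cdot)=u_0\in C^2([0,\infty))$, where
$$
u_0(0)=0,\quad u_0(\infty)=U,\quad u_0'>0,\quad \log u_0'\ \text{is concave},\quad u_0''(0)\le Vu_0'(0).
$$
\end{itemize}
The first is the classical problem of a semi-infinite plate in a uniform stream. The second covers, for instance, the Blasius profile, $U\tanh y$ and $U(1-e^{-y})$.

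Two effects compete in \eqref{eq1}-\eqref{eq2}. Viscosity carries the momentum of the outer stream towards the plate, at a speed which decays like $x^{-1/2}$, while injection pushes it away at the constant speed $V$. Injection eventually prevails, and $\tau$ vanishes at a finite point $x_*$. Oleinik's theory \cite{OS} provides solutions as long as the layer is attached, but does not say how they end. The description of solutions near a point of zero wall shear is one of the open problems listed in \cite[p.~501]{OS}.

Much progress has been made when the wall is impermeable and separation is caused by an adverse pressure gradient. Goldstein \cite{Go48} predicted that $\tau$ then vanishes like $(x_*-x)^{1/2}$, and Dalibard and Masmoudi \cite{DM19} proved this for a class of well-prepared data. Shen, Wang and Zhang \cite{SWZ21} obtained the bound $\tau\le C(x_*-x)^{1/4}$ for general increasing data. Recently, Duong, Ghoul, Iyer and Maekawa \cite{DGIM} constructed solutions with each of the rates $(x_*-x)^{k/2}$, $k\ge1$, and proved the stability of the first one. All these results rest on the limit profile $p'y^2/2$, where $p'>0$ is the pressure gradient, and this profile has no counterpart in \eqref{eq1}. For porous walls, the recent work \cite{LW} deals with suction, in which case the layer remains attached.

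For injection we know of no rigorous result on the rate. Catherall, Stewartson and Williams \cite{CSW65} integrated the problem (LE) numerically, found $x_*\approx0.7456\,U/V^2$, and studied the singularity by formal expansions; see also \cite{BS69}. The law usually quoted from their work is
\begin{equation}\label{CSW}
\tau(x)\approx{\rm const}\cdot\left(\frac{x_*-x}{\log(x_*-x)}\right)^2 .
\end{equation}
Our purpose is to determine the true law, including its constant. It turns out to differ from \eqref{CSW} by almost a full power of $x_*-x$.

\bigskip

\noindent\textbf{Main results}. The first statement is of a classical nature. It is included so that the next two are unconditional.

\begin{theorem}[Blow-off at a finite distance]\label{th.exist}
Assume {\rm (LE)} or {\rm (LC)}. There are $x_*\in(0,\infty)$ and an attached solution to \eqref{eq1}-\eqref{eq2} on $(0,x_*)$, of which every attached solution with the same inlet condition is a restriction. Its wall shear is non-increasing and $\tau(x)\to0$ as $x\to x_*$.
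\end{theorem}

The next theorem is the main result of the paper.

\begin{theorem}[Blow-off law]\label{th.law}
Assume {\rm (LE)} or {\rm (LC)}, and let $\gamma$ be Euler's constant. Then
\begin{equation}\label{law}
\lim_{x\to x_*}\ \frac{\tau(x)}{x_*-x}\ e^{\sqrt{2|\log(x_*-x)|}}=e^{-2-\gamma}\,V^3 .
\end{equation}
\end{theorem}

In particular, \eqref{CSW} fails for the very problem for which it was proposed. The limit in \eqref{law} retains no memory of $U$ or of the inlet. The same expression, with the same factor $e^{-2-\gamma}$, gives the square of the concentration scale in the two-dimensional Keller-Segel system, see \cite{CGMN22,HV96,Mi22,RS14}. We use neither the results nor the spectral methods of these works.

We finally describe the layer as a whole.

\begin{theorem}[Lift-off and final profile]\label{th.lift}
Assume {\rm (LE)} or {\rm (LC)}, and set
$$
d(x):=\frac1V\left(|\log(x_*-x)|+\sqrt{2|\log(x_*-x)|}\right).
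$$
There is a smooth increasing bijection $u_*:\real\to(0,U)$ such that
$$
\lim_{x\to x_*}\ \sup_{y\ge0}\big|u(x,y)-u_*(y-d(x))\big|=0 .
$$
Moreover, $u_*'=Vu_*\,[1-\beta(u_*)]$, where
\begin{equation}\label{betalaw}
\beta(\eta)\sim e^{-2-\gamma}\sqrt{2|\log\eta|}\;e^{-\sqrt{2|\log\eta|}}\qquad\text{as }\eta\to0 .
\end{equation}
\end{theorem}

Let us explain the approach. Written as a function $\Om$ of $x$ and $\eta=u$, the shear $\partial_yu$ solves a degenerate parabolic equation, and blow-off means that $\Om$ vanishes at the single point $(x_*,0)$. We borrow the strategy by which Iagar, Lauren\c cot and Stinner \cite{ILS17} proved single point extinction for viscous Hamilton-Jacobi equations, and which has its roots in \cite{FH87,FML85}. An explicit stationary solution vanishing at one point fixes the scale. An auxiliary function $J$, made of a derivative of the solution and a lower order term of that scale, is then shown to keep its sign, and this prevents the solution from being too flat at the extinction point. Here the stationary solution is $\Om=V\eta$ and, essentially, $J=\partial_x\Om+\delta\eta$.

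The inequality $J\le0$ does not give the rate by itself. We couple it with an integral relation for $\tau$, obtained from a Laplace transform in $\eta$. This transform is Feller's tool \cite{Fe51} for the equation $\partial_xh=V^2\eta\,\partial_\eta^2h$, which is the linearization at $V\eta$. Nonlocal relations of a similar type govern the scaling parameter in gluing constructions such as \cite{DPW20}. Ours is derived for the given solution, with no preparation of the data. It leaves two possibilities: either \eqref{law} holds, or $\tau=O((x_*-x)^{7/4})$. The second one, which contains \eqref{CSW}, is ruled out by $J\le0$. Inlet profiles which do not satisfy (LC) are not treated here, and other rates may well occur for them.

\bigskip

\noindent\textbf{Organization of the paper.} Section~\ref{sec.wp} introduces the Crocco variables and states the well-posedness result behind Theorem~\ref{th.exist}. The auxiliary function is studied in Section~\ref{sec.J}. In Section~\ref{sec.first} we show that $\tau=o(x_*-x)$, and in Section~\ref{sec.int} we derive the integral relation. The fast regime is isolated and excluded in Section~\ref{sec.fast}. Theorems~\ref{th.law} and~\ref{th.lift} are proved in Section~\ref{sec.law}. The Appendix contains the construction of the solution.

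\medskip

\noindent\textbf{Notation.} Replacing $(u,v)$ by $(u,v/V)(x/V^2,y/V)$, we assume from now on that $V=1$. This divides $\tau$ by $V$ and multiplies $x_*-x$ by $V^2$, and the theorems for general $V$ follow. The letters $c$ and $C$ denote positive constants which may depend on the solution.

\section{Well-posedness}\label{sec.wp}

Given an attached solution, define $\Om$ by $\Om(x,u(x,y))=\partial_yu(x,y)$. In the variables $x$ and $\psi$, where $\psi$ is the stream function, $u$ solves the porous medium equation $\partial_xu=\partial_\psi(u\partial_\psi u)$, and $\Om=u\partial_\psi u$ is its flux. Hence $\Om$ is smooth for $0<\eta<U$, and it solves Crocco's problem
\begin{equation}\label{crocco}
\eta\,\partial_x\Om=\Om^2\partial_\eta^2\Om\quad\text{for }0<\eta<U,\qquad \partial_\eta\Om(x,0)=1,\qquad\Om(x,U)=0 .
\end{equation}
Here $\Om$ is continuous for $0\le\eta\le U$, the derivative $\partial_\eta\Om=\partial_y^2u/\partial_yu$ is continuous up to $\eta=0$, and $\tau(x)=\Om(x,0)$. The equation has the conservative form
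\begin{equation}\label{cons}
\partial_x(\eta/\Om)=-\partial_\eta^2\Om .
\end{equation}
In case (LC), the function $\Om_0$ associated with $u_0$ is concave, with $\Om_0'(0)\le1$ and $\Om_0(U)=0$.

The following result contains Theorem~\ref{th.exist}. It is proved in the Appendix.

\begin{proposition}\label{prop.wp}
Assume {\rm (LE)} or {\rm (LC)}. There are $x_*\in(0,\infty)$ and an attached solution on $(0,x_*)$ of which every attached solution with the same inlet condition is a restriction. It satisfies
\begin{equation}\label{mono}
\partial_x\Om\le0,\qquad\partial_\eta^2\Om\le0,\qquad\lim_{x\to x_*}\tau(x)=0 .
\end{equation}
In addition, $\partial_x\Om$ is bounded and $\Om\ge c\,\eta(U-\eta)$ in $[x_*/4,x_*)\times(0,U)$.
\end{proposition}

By concavity, $\tau(1-\eta/U)\le\Om\le\tau+\eta$. Thus there is $c_0>0$ such that
\begin{equation}\label{twosided}
c_0(\tau(x)+\eta)\le\Om(x,\eta)\le\tau(x)+\eta\qquad\text{in }[x_*/4,x_*)\times[0,U/2].
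\end{equation}
For $\eta$ in a compact subset of $(0,U)$, equation \eqref{crocco} is uniformly parabolic up to $x=x_*$, with a Lipschitz continuous coefficient. By Schauder estimates, $\Om$ extends smoothly to $(0,x_*]\times(0,U)$. The final shear $\Om_*:=\Om(x_*,\cdot)$ is concave and positive in $(0,U)$, with $\Om_*(\eta)\le\eta$ and $\Om_*(U)=0$. In particular, it becomes extinct at the wall only.

\section{The auxiliary function}\label{sec.J}

In this section we make the first inequality in \eqref{mono} quantitative, uniformly up to the blow-off point.

\begin{lemma}\label{lem.J}
There are $\delta>0$ and $\eta_1\in(0,U/2)$ such that
\begin{equation}\label{jay}
\partial_x\Om+\delta\eta\le0\qquad\text{in }[x_*/2,x_*)\times(0,\eta_1].
\end{equation}
Consequently, for $x\in[x_*/2,x_*)$,
\begin{equation}\label{strict}
\Om(x,\eta)\le\tau(x)+\eta-\frac\delta8\,(\eta-\tau(x))^2\qquad\text{if }\tau(x)\le\eta\le\eta_1 .
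\end{equation}
\end{lemma}

\begin{proof}
The function $Z:=-\partial_x\Om\ge0$ solves
\begin{equation}\label{eqZ}
\eta\,\partial_xZ=\Om^2\partial_\eta^2Z-\frac{2\eta Z^2}{\Om}.
\end{equation}
The boundary conditions in \eqref{crocco} prevent $\Om(x,\cdot)$ from being affine, so $Z(x,\cdot)\not\equiv0$ for every $x<x_*$. By the strong maximum principle, $Z>0$ in $(0,x_*]\times(0,U)$.

Set $x_1:=x_*/4$ and $x_2:=x_*/2$. Choose $\eta_1<\min\{1,U/2\}$ so small that $k:=2\eta_1/(x_2-x_1)$ satisfies $k\eta_1\le c_0^2\tau(x_2)^2$. By \eqref{twosided}, $k\eta_1\le\Om^2$ in $[x_1,x_2]\times[0,\eta_1]$. Next choose $\delta\in(0,c_0^3/8)$ such that $Z(x,\eta_1)\ge2\delta\eta_1$ on $[x_1,x_*]$, and define
$$
J(x,\eta):=\partial_x\Om(x,\eta)+\delta\left[\eta+\eta^2-k(x_2-x)_+\right].
$$
Then $J\le0$ for $x=x_1$ and for $\eta=\eta_1$, and $J\le2\delta\eta$ everywhere.

Assume that $J$ takes a positive value in $[x_1,x_3]\times(0,\eta_1]$ for some $x_3<x_*$. Its maximum on this set is then attained at a point with $x>x_1$ and $0<\eta<\eta_1$. At that point $0\le Z\le2\delta\eta$ and $\partial_\eta^2Z\ge2\delta$. Moreover, $\partial_xZ\le\delta k$ if $x\le x_2$, and $\partial_xZ\le0$ if $x>x_2$. In both cases $\eta\,\partial_xZ\le\delta\Om^2$. However, \eqref{eqZ} and \eqref{twosided} give
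$$
\eta\,\partial_xZ\ge2\delta\Om^2-\frac{8\delta^2\eta^3}{\Om}\ge\delta\Om^2\left(2-\frac{8\delta}{c_0^3}\right)>\delta\Om^2,
$$
a contradiction. Hence $J\le0$, which implies \eqref{jay}.

For $\tau\le\eta\le\eta_1$, we deduce that $-\partial_\eta^2\Om=\eta Z/\Om^2\ge\delta\eta^2/(\tau+\eta)^2\ge\delta/4$. Integrating twice, and using concavity on $[0,\tau]$, we obtain \eqref{strict}.
\end{proof}

\section{A first bound on the wall shear}\label{sec.first}

From now on we use the distance $s:=x_*-x$ as a variable, and write $\tau(s)$ and $\Om(s,\eta)$ accordingly. We set
\begin{equation}\label{defs}
w:=\frac{\tau}{s},\qquad h:=\Om-\eta,\qquad m:=\frac h\Om=1-\frac\eta\Om,\qquad\beta(\eta):=1-\frac{\Om_*(\eta)}{\eta},
\end{equation}
and put $\beta(\eta):=1$ for $\eta\ge U$. The function $\beta$ is continuous and non-decreasing, with values in $[0,1]$. The function $h$ is non-decreasing in $s$, and concave and non-increasing in $\eta$, with
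\begin{equation}\label{hb}
-\eta\beta(\eta)=h(0,\eta)\le h(s,\eta)\le h(s,0)=\tau(s).
\end{equation}
By \eqref{twosided} and concavity, $|m|+|\partial_\eta h|\le C$ in $[0,x_*/2]\times(0,\eta_1]$. Also, for small $s$,
\begin{equation}\label{lip}
0\le\tau(s)-h(s,\eta)\le\eta\,\big[w(s)+\beta(\max\{s,\eta\})\big],\qquad0<\eta\le\eta_1 .
\end{equation}
Indeed, this follows from \eqref{hb} for $\eta\ge s$, and $(\tau-h)/\eta$ is non-decreasing in $\eta$. Finally, \eqref{cons} reads
\begin{equation}\label{eqm}
\partial_sm=-\partial_\eta^2h,\qquad\partial_\eta h(s,0)=0 .
\end{equation}

\begin{lemma}\label{lem.first}
We have $w(s)\to0$ as $s\to0$ and $\beta(\eta)\to0$ as $\eta\to0$. Moreover, for small $s$,
\begin{equation}\label{wlogw}
w(s)\log\frac1{w(s)}\le C\beta(2s).
\end{equation}
\end{lemma}

\begin{proof}
Let $D(s,\eta):=h(s,\eta)-h(0,\eta)\ge0$. Since $\Om_*\le\eta$ and $\Om\le\tau+\eta$, we have $m(s,\eta)-m(0,\eta)=\eta D/(\Om_*\Om)\ge D/(\tau+\eta)$. Integrating \eqref{eqm} therefore gives, for $0<\rho\le\eta_1$,
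\begin{equation}\label{mass}
\int_0^\rho\frac{D(s,\eta)}{\tau(s)+\eta}\,d\eta\le\int_0^\rho\big[m(s,\eta)-m(0,\eta)\big]\,d\eta=\int_0^s|\partial_\eta h(s',\rho)|\,ds' .
\end{equation}

Set $\beta_0:=\beta(0+)$. Take any sequence $s_n\to0$, and let $r_n:=\max\{s_n,\tau(s_n)\}$ and $D_n(z):=D(s_n,r_nz)/r_n$. These functions are uniformly Lipschitz continuous and $D_n(0)\le1$. A subsequence thus converges locally uniformly on $[0,\infty)$ to some $D_\infty\ge0$. Since $h(0,r_nz)/r_n\to-\beta_0z$, the function $D_\infty$ is concave, hence non-decreasing. The right-hand side of \eqref{mass} is at most $Cs$, so that
$$
\int_0^\infty\frac{D_\infty(z)}{1+z}\,dz\le C .
$$
This forces $D_\infty\equiv0$. Evaluating at $z=0$ shows that $\tau(s_n)/r_n\to0$. We conclude that $w(s)\to0$, and that $h(s,sz)/s\to-\beta_0z$ for every $z>0$.

Now fix $z>0$. For $s'\le s$, concavity and monotonicity yield
$$
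|\partial_\eta h(s',sz)|\ge\frac{\tau(s')-h(s',sz)}{sz}\ge-\frac{h(s,sz)}{sz}=\beta_0+o(1).
$$
For $\rho=sz$, the middle term in \eqref{mass} is at most $Csz$, because $m$ is bounded. Hence $\beta_0\le Cz$ for all $z>0$, that is, $\beta_0=0$.

Finally, take $\rho=s$ in \eqref{mass}. By \eqref{lip}, $D\ge\tau-\eta(w+\beta(s))$ on $(0,s)$. By concavity and \eqref{hb},
$$
|\partial_\eta h(s',s)|\le\frac{h(s',s)-h(s',2s)}{s}\le w(s)+2\beta(2s).
$$
Therefore $w\,[\log(1+1/w)-2]\le3\beta(2s)$, and \eqref{wlogw} follows since $w\to0$.
\end{proof}

We do not know yet that $\beta$ varies regularly, so error terms will be measured by the envelope
$$
b(r):=\max_{\rho>0}\ \min\left\{1,(r/\rho)^{3/4}\right\}\beta(\rho),\qquad r>0 .
$$
It is non-decreasing and $b(0+)=0$. It also satisfies
\begin{equation}\label{bprop}
\beta\le b\le1,\qquad b(zr)\le z^{3/4}b(r)\ \text{ for }z\ge1,\qquad b(r)\ge(r/U)^{3/4}\ \text{ for }r\le U .
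\end{equation}
By Lemma~\ref{lem.first}, $w=o(b)$ as $s\to0$. We fix $s_0<\min\{x_*/2,\eta_1/2\}$ so small that \eqref{lip} holds and
\begin{equation}\label{wb}
w\le\min\{b,1/4\},\qquad w\log(1/w)\le Cb\qquad\text{on }(0,s_0].
\end{equation}
Then \eqref{twosided} and \eqref{lip} give, for $0<s\le s_0$ and $0<\eta\le\eta_1$,
\begin{equation}\label{inner}
0\le\frac{\tau}{\tau+\eta}-m=\frac{\eta\,(\tau-h)}{\Om\,(\tau+\eta)}\le Cb(\max\{s,\eta\}).
\end{equation}

\section{An integral relation for the wall shear}\label{sec.int}

We now turn \eqref{eqm} into a transport equation. For $a>0$, define
$$
M(s,a):=\int_0^{\eta_1}m(s,\eta)\,e^{-\eta/a}\,d\eta .
$$
We integrate by parts twice in \eqref{eqm} and use the identity $h-\eta m=h^2/\Om$. This gives
\begin{equation}\label{transport}
\partial_sM+\partial_aM=\frac{\tau(s)}a-P(s,a),
\end{equation}
where
$$
P(s,a):=\frac1{a^2}\int_0^{\eta_1}\frac{h^2}{\Om}\,e^{-\eta/a}\,d\eta+\left(\partial_\eta h+\frac ha\right)(s,\eta_1)\,e^{-\eta_1/a}.
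$$
The term $P$ is quadratically small, in the following sense.

\begin{lemma}\label{lem.P}
For $0<s\le r\le s_0$, $0<a\le3r$ and $j\in\{0,1,2\}$,
$$
|\partial_a^jP(s,a)|\le C\,r^2\,b(r)^2\,a^{-j-2}.
$$
\end{lemma}

\begin{proof}
By \eqref{twosided}, \eqref{hb} and the monotonicity of $\tau$,
$$
\frac{h^2}\Om\le C\left[\frac{\tau(r)^2}{\tau(r)+\eta}+\eta\,\beta(\eta)^2\right].
$$
Also $|\partial_a^j(a^{-2}e^{-\eta/a})|\le Ca^{-j-2}e^{-\eta/(6r)}$. By \eqref{bprop} and \eqref{wb}, the contribution of the integral is thus at most
$$
Ca^{-j-2}\left[\tau(r)^2\log\frac1{w(r)}+r^2b(r)^2\right]\le Cr^2b(r)^2a^{-j-2}.
$$
The contribution of the boundary term is at most $Ca^{2-j}\le Cr^4a^{-j-2}$, and $r^2\le Cb(r)^2$ by \eqref{bprop}.
\end{proof}

The characteristic of \eqref{transport} which ends at the blow-off point is $a=s$. Along it we set
$$
A(s):=M(s,s),\qquad B(s):=-\partial_aM(s,s)=-\int_0^{\eta_1/s}m(s,sz)\,ze^{-z}\,dz .
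$$
Since $m$ is bounded, $A(0+)=0$. From \eqref{inner}, \eqref{transport} and Lemma~\ref{lem.P}, we obtain
\begin{equation}\label{AB}
\frac{A(s)}s=\int_0^1w(sz)\,dz+O(b^2),\qquad sB'(s)=w+O(b^2),\qquad|B|\le Cb .
\end{equation}
Here and below, $w$, $b$ and $B$ are evaluated at $s$ when no argument is shown. We also introduce
$$
K_\e(s):=\int_1^{s_0/s}\frac{w(sz)}{z\,(z-1+\e)}\,dz,\qquad R(s):=\int_1^{s_0/s}\frac{b(sz)^2}{z^2}\,dz .
$$

\begin{proposition}\label{prop.int}
Let $0<s\le s_0/2$. For $0<\e\le2$,
\begin{equation}\label{taylor}
\frac{M(s,\e s)}s+(1-\e)^2K_\e=\frac As+(1-\e)B+O\left(\frac{b^2}\e+R\right).
\end{equation}
For $2w(s)\le\e\le1$,
\begin{equation}\label{main}
w\left[\log\frac\e w-\gamma\right]+(1-\e)^2K_\e=\frac As+B+O\left(\e b+\frac{b^2}\e+R\right).
\end{equation}
The implied constants do not depend on $s$ or $\e$.
\end{proposition}

\begin{proof}
Integrating \eqref{transport} along a characteristic gives, for $\xi>-s$,
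$$
M(s,s+\xi)=M(s_0,s_0+\xi)-\int_s^{s_0}\left[\frac{\tau(s')}{s'+\xi}-P(s',s'+\xi)\right]ds' .
$$
We subtract from each term its Taylor polynomial of degree one at $\xi=0$, and then take $\xi=(\e-1)s$, so that $|\xi|\le s$. The left-hand side becomes $M(s,\e s)-A+\xi B$. The term containing $\tau$ becomes exactly
$$
-\xi^2\int_s^{s_0}\frac{\tau(s')}{s'^2(s'+\xi)}\,ds'=-s\,(1-\e)^2K_\e(s).
$$
The term $M(s_0,s_0+\xi)$ leaves a remainder $O(s^2)$. This is $O(sR)$, because $R(s)\ge s\int_{s_0/2}^{s_0}b(s')^2s'^{-2}ds'$. It remains to estimate the integral of
$$
P(s',s'+\xi)-P(s',s')-\xi\,\partial_aP(s',s').
$$
For $s'\ge2s$, Taylor's formula and Lemma~\ref{lem.P} bound this quantity by $Cs^2b(s')^2/s'^2$, whose integral is $O(sR)$. For $s\le s'\le2s$, we apply Lemma~\ref{lem.P} with $r=2s$ to each of the three terms. We get the bound $Cs^2b(s)^2/(s'+\xi)^2$, whose integral is $O(sb^2/\e)$. This proves \eqref{taylor}.

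Now let $2w\le\e\le1$. By \eqref{inner} and \eqref{bprop},
$$
M(s,\e s)=\int_0^\infty\frac{\tau}{\tau+\eta}\,e^{-\eta/(\e s)}\,d\eta+O(\e sb).
$$
The integral equals $\tau e^{\zeta}E_1(\zeta)$, where $\zeta=w/\e\le1/2$ and $E_1$ is the exponential integral. Recall that
$$
e^\zeta E_1(\zeta)=\log\frac1\zeta-\gamma+O\left(\zeta\log\frac1\zeta\right),\qquad0<\zeta\le\frac12 .
$$
By \eqref{wb}, $w\zeta\log(1/\zeta)\le Cb^2/\e$. Inserting this in \eqref{taylor} and using $|B|\le Cb$ gives \eqref{main}.
\end{proof}

\section{Exclusion of fast blow-off}\label{sec.fast}

This section shows that the error terms in \eqref{main} are indeed of lower order. We first obtain an alternative, and then use Lemma~\ref{lem.J} to discard one of its branches.

\subsection{An alternative}

\begin{lemma}\label{lem.alt}
As $s\to0$, we have $B=\beta+o(b)$. Moreover, either $b(s)\le4\beta(s)$ for all small $s$, or $b(s)\le Cs^{3/4}$ for all small $s$.
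\end{lemma}

\begin{proof}
Since $w=o(b)$ and $b\to0$, it follows from \eqref{bprop}, \eqref{AB} and dominated convergence that $A/s$, $K_2$ and $R$ are all $o(b)$. Thus \eqref{taylor} with $\e=2$ gives $M(s,2s)/s=-B+o(b)$. Next, integrating \eqref{transport} from $(0,s)$ to $(s,2s)$ and using Lemma~\ref{lem.P}, we find $M(0,s)=M(s,2s)+O(\tau+sb^2)$. Finally, $m(0,\cdot)=-\beta/(1-\beta)=-\beta+O(\beta^2)$ on $(0,\eta_1]$. Altogether,
$$
\bar\beta(s):=\int_0^\infty\beta(sz)\,e^{-z}\,dz=B(s)+o(b(s)).
$$
By \eqref{AB}, $B(2s)-B(s)=o(b)$, so that $\bar\beta(2s)-\bar\beta(s)=o(b)$. The integrand of this difference is non-negative. Keeping only $z\in[1,4/3]$, we obtain $\beta(2s)-\beta(4s/3)=o(b)$. By iteration and monotonicity,
\begin{equation}\label{slow}
\beta(sz)-\beta(s)=o(b(s))\qquad\text{for every fixed }z>0 .
\end{equation}
Dominated convergence now gives $\bar\beta=\beta+o(b)$, which proves the first assertion.

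By \eqref{slow}, there is $r_*>0$ such that $\beta(r)-\beta(r/2)\le b(r)/20$ for $r\le r_*$. Suppose first that $b(r)\le2\beta(r)$ for some $r\le r_*$. Then $\beta(r/2)\ge9\beta(r)/10$, and the definition of $b$ gives
$$
b(r/2)\le\max\{\beta(r),2^{-3/4}b(r)\}\le2^{1/4}\beta(r)\le2\beta(r/2).
$$
By induction, $b\le2\beta$ at all the points $2^{-k}r$. By \eqref{bprop} and monotonicity, $b\le4\beta$ on $(0,r]$.

Suppose now that $b>2\beta$ on $(0,r_*]$, and let $r\le r_*$. The maximum defining $b(r)$ is attained at some $\rho\ge r$. If $\rho\le r_*$, then
$$
b(r)=(r/\rho)^{3/4}\beta(\rho)<(r/\rho)^{3/4}b(\rho)\le b(r),
$$
which is absurd. Hence $\rho>r_*$ and $b(r)\le(r/r_*)^{3/4}$.
\end{proof}

\subsection{The second case does not occur}

\begin{proposition}\label{prop.slow}
For small $s$ we have $0<B\le Cb$ and $b\le CB$. Moreover, $B(s)\sim\beta(s)$ as $s\to0$.
\end{proposition}

\begin{proof}
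By Lemma~\ref{lem.alt} and \eqref{AB}, it suffices to rule out the bound $b\le Cs^{3/4}$. Assume that it holds. Then $w\le Cs^{3/4}$ and $R\le Cs$. Set
$$
B_0(s):=\int_0^s\frac{w(s')}{s'}\,ds'\le Cs^{3/4}.
$$
By \eqref{AB},
\begin{equation}\label{AB0}
B=B_0+O(s^{3/2}),\qquad-Cs^{3/2}\le\frac As\le B_0+Cs^{3/2}.
\end{equation}

We first derive a lower bound on $w$ from Lemma~\ref{lem.J}. For $s/2\le\eta\le s$, we have $\tau\le s/4$, and \eqref{strict} and \eqref{inner} give
$$
\frac\tau{\tau+\eta}-m\ge\frac\delta8\,\frac{\eta\,(\eta-\tau)^2}{(\tau+\eta)^2}\ge cs .
$$
For the other values of $\eta$ we simply use $m\le\tau/(\tau+\eta)$. It follows that
$$
A=M(s,s)\le C\tau\log(1/w)-cs^2 .
$$
Comparing with \eqref{AB0}, we find $w\log(1/w)\ge cs$, whence $w\ge cs/\log(1/s)$ for small $s$. Therefore, for any $\e\le1$,
\begin{equation}\label{diverge}
\frac{K_\e(s)}s\ge\int_s^{s_0}\frac{w(s')}{s'^2}\,ds'\longrightarrow\infty\qquad\text{as }s\to0 .
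\end{equation}

We now apply \eqref{main} with $\e=s^{1/4}$. The error term is $O(s)$, and $\e/w\ge cs^{-1/2}$. Together with \eqref{AB0}, this gives for small $s$
$$
\frac w4\log\frac1s+\frac{K_\e}2\le2B_0+Cs .
$$
By \eqref{diverge}, the term $Cs$ is absorbed by $K_\e/2$. Thus $sB_0'=w\le8B_0/\log(1/s)$. Integrating, we get $B_0(s)\ge c\,[\log(1/s)]^{-8}$, which contradicts $B_0\le Cs^{3/4}$.
\end{proof}

\section{The blow-off law}\label{sec.law}

We are now able to solve \eqref{main} asymptotically. Throughout this section $s$ is small, and
$$
\ell:=\log\frac1B\longrightarrow\infty,\qquad\mu:=\frac B\ell .
$$

\subsection{The wall shear}

\begin{lemma}\label{lem.rel}
As $s\to0$,
\begin{equation}\label{rel}
\log\frac1w=\ell+\log\ell+o(1),\qquad\frac Bw=\ell+\log\ell-\gamma-1+o(1).
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{wb} and Proposition~\ref{prop.slow}, $w\le CB$ and $w\log(1/w)\le CB$, so that $w\le C\mu$. Then \eqref{AB} shows that $sB'/B$ and $s\mu'/\mu$ are $O(1/\ell)$. Consequently, $\mu(sz)/\mu(s)\to1$ for every fixed $z>0$, and $\mu(sz)/\mu(s)=1+O(1/\ell)$ for $z\in[1,2]$. It also follows that
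\begin{equation}\label{potter}
\frac{w(sz)}{\mu(s)}+\frac{b(sz)}{B(s)}\le C\max\{z,1/z\}^{1/4},\qquad0<z\le s_0/s .
\end{equation}
In particular $R\le CB^2$. We choose $\e:=\ell^{-2}$, which is admissible in \eqref{main}. The error term is then $O(B\ell^{-2})$, and we have
\begin{equation}\label{main2}
w\left[\log\frac1w-\log\frac1\e-\gamma\right]+(1-\e)^2K_\e=\frac As+B+O\left(\frac\mu\ell\right).
\end{equation}

We use this relation twice. Note that
\begin{equation}\label{kernel}
\int_1^\infty\frac{dz}{z\,(z-1+\e)}=\frac{\log(1/\e)}{1-\e}.
\end{equation}
By \eqref{AB}, \eqref{potter} and \eqref{kernel}, $A/s=O(\mu)$ and $K_\e=O(\mu\log\ell)$. Hence \eqref{main2} gives
$$
w\log\frac1w=B\left[1+O\left(\frac{\log\ell}\ell\right)\right].
$$
Taking logarithms, we obtain the first formula in \eqref{rel}, and then
$$
w=\mu\left[1+O\left(\frac{\log\ell}\ell\right)\right].
$$

It follows that $w(sz)/w(s)\to1$ for every fixed $z>0$, and that $w(sz)/w(s)=1+O(\log\ell/\ell)$ for $z\in[1,2]$. By \eqref{AB}, \eqref{potter} and dominated convergence, $A/s=w\,[1+o(1)]$. We next compare $K_\e/w$ with the integral \eqref{kernel}. The interval $[1,2]$ contributes $O(\log^2\ell/\ell)$ to the difference. The interval $[2,\infty)$, on which the kernel is at most $2/z^2$, contributes $o(1)$ by dominated convergence. Therefore
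$$
(1-\e)^2K_\e=w\left[\log\frac1\e+o(1)\right].
$$
The terms $\log(1/\e)$ now cancel in \eqref{main2}, and we are left with
$$
B=w\left[\log\frac1w-\gamma-1+o(1)\right].
$$
This is the second formula in \eqref{rel}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th.law}]
Let $\sigma:=\log(1/s)$. By \eqref{AB} and \eqref{rel},
$$
\frac{d\ell}{d\sigma}=\frac{sB'}B=\frac wB+O(B)=\frac1{\ell+\log\ell-\gamma-1+o(1)} .
$$
Thus $\ell$ is an increasing function of $\sigma$ for large $\sigma$, and an integration gives
$$
2\sigma=\ell^2+2\ell\log\ell-2(\gamma+2)\ell+o(\ell)=(\ell+\log\ell-\gamma-2)^2+o(\ell).
$$
Taking square roots and using \eqref{rel} once more, we arrive at
\begin{equation}\label{final}
\log\frac1w=\sqrt{2\sigma}+\gamma+2+o(1),\qquad\ell\sim\sqrt{2\sigma}.
\end{equation}
The first formula is \eqref{law} for $V=1$.
\end{proof}

\subsection{The lifted layer}

\begin{proof}[Proof of Theorem~\ref{th.lift}]
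By Proposition~\ref{prop.slow} and \eqref{rel}, $\beta\sim B\sim w\ell$. Hence \eqref{betalaw} follows from \eqref{final}. In particular, $b(\eta)/\eta$ is integrable near $\eta=0$.

For $\rho\in(0,\eta_1]$, the height at which $u=\rho$ is
$$
y(s,\rho)=\int_0^\rho\frac{d\eta}{\Om}=\log\left(1+\frac\rho\tau\right)+\int_0^\rho\frac{\tau-h}{\Om\,(\tau+\eta)}\,d\eta .
$$
By \eqref{twosided} and \eqref{lip}, the last integrand lies between $0$ and $Cb(\max\{s,\eta\})/(\tau+\eta)$. Its integral over $(0,s)$ is thus $O(b\log(1/w))=O(\ell e^{-\ell})$, which tends to zero. On $(s,\rho)$ it is dominated by $Cb(\eta)/\eta$. Since \eqref{final} means that $\log(1/\tau)=d(x)+\gamma+2+o(1)$, we obtain
$$
y(s,\rho)-d(x)\longrightarrow Y(\rho):=\gamma+2+\log\rho+\int_0^\rho\left(\frac1{\Om_*(\eta)}-\frac1\eta\right)d\eta .
$$
This convergence extends to all $\rho\in(0,U)$, because $\Om\to\Om_*>0$ locally uniformly in $(0,U)$. The function $Y$ is smooth, with $Y'=1/\Om_*$ and $Y(0+)=-\infty$. Also $Y(U-)=\infty$, since $\Om_*\le\Om(s,\cdot)$ and $y(s,U-)=\infty$.

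Let $u_*:=Y^{-1}$. Then $u_*'=\Om_*(u_*)=u_*[1-\beta(u_*)]$. Extend $u$ by zero for $y<0$. The functions $u(x,\cdot+d(x))$ are monotone, take values in $[0,U]$, and converge pointwise to $u_*$. As $u_*$ is continuous, with limits $0$ and $U$ at $\mp\infty$, the convergence is uniform on $\real$.
\end{proof}

\appendix

\section{Proof of Proposition~\ref{prop.wp}}

We return to the variable $x$. The symbol $\e$ now denotes a regularization parameter.

\subsection{Uniqueness}

Let $\Om_1$ and $\Om_2$ be the Crocco functions of two attached solutions, and set
$$
G:=\Om_2-\Om_1,\qquad W:=\frac\eta{\Om_1}-\frac\eta{\Om_2}.
$$
These functions have the same sign, $\partial_xW=\partial_\eta^2G$ by \eqref{cons}, and $\partial_\eta G(x,0)=0$. For small $\kappa>0$, let $\omega\ge0$ be a smooth convex function which equals $U-\kappa-\eta$ on $[0,U-2\kappa]$ and vanishes near $U$. Then $\omega''$ has unit mass and is supported in $[U-2\kappa,U)$. Kato's inequality gives, for $0<x'<x$,
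$$
\int_0^U\omega\,W_+(x)\,d\eta\le\int_0^U\omega\,W_+(x')\,d\eta+\int_{x'}^x\int_0^U\omega''\,G_+\,d\eta\,dx'',
$$
since the boundary term $\omega'(0)G_+(\cdot,0)$ is non-positive.

In case (LC), the first term on the right tends to zero as $x'\to0$. The second one then tends to zero with $\kappa$, because $G_+\le\Om_2\to0$ uniformly as $\eta\to U$. Hence $\Om_2\le\Om_1$. In case (LE), $\int_0^\rho d\eta/\Om_1(x',\eta)\to0$ as $x'\to0$ for every $\rho<U$. The same argument then applies to $\Om_1$ and $\Om_2(\cdot+x_0,\cdot)$ for any small $x_0>0$, and we let $x_0\to0$. By symmetry, $\Om_1=\Om_2$ on their common interval of existence.

\subsection{A regularized problem}

In case (LE) we put $\Om_0:=\infty$ on $[0,U)$. For small $\e>0$, consider
\begin{equation}\label{approx}
(\eta+\e)\,\partial_x\Om_\e=\Om_\e^2\,\partial_\eta^2\Om_\e,\qquad\partial_\eta\Om_\e(x,0)=1,\qquad\Om_\e(x,U)=\e .
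\end{equation}
We take smooth concave initial data $\Om_{0,\e}\ge\e$ which satisfy the boundary conditions and are affine near both endpoints. They are chosen to converge to $\Om_0$, uniformly in case (LC) and locally uniformly on $[0,U)$ in case (LE). By classical theory \cite{LSU}, \eqref{approx} has a smooth positive solution on a maximal interval $[0,X_\e)$, and it can be continued as long as it stays bounded and bounded away from zero.

The function $Z_\e:=-\partial_x\Om_\e$ solves \eqref{eqZ} with $\eta+\e$ in place of the coefficient $\eta$. It satisfies $\partial_\eta Z_\e(x,0)=Z_\e(x,U)=0$ and $Z_\e(0,\cdot)\ge0$. Hence $Z_\e\ge0$, and $\Om_\e(x,\cdot)$ is concave. Its minimum is attained at an endpoint, so either $X_\e=\infty$ or $\Om_\e(X_\e-,0)=0$.

We use the following comparison argument. Let $\Phi$ be concave in $\eta$, with $\partial_\eta\Phi(x,0)>1$ and $(\eta+\e)\partial_x\Phi<\Phi^2\partial_\eta^2\Phi$ wherever $\Phi>0$. If $\Phi\le\Om_\e$ for $x=0$ and for $\eta=U$, then $\Phi\le\Om_\e$ everywhere. Indeed, at a negative minimum of $\Om_\e-\Phi$ we would have $0<\eta<U$ and $0<\Om_\e<\Phi$. Then $\Om_\e^2\partial_\eta^2\Om_\e\ge\Phi^2\partial_\eta^2\Phi$ and $\partial_x(\Om_\e-\Phi)>0$, which is impossible. Positive concave supersolutions are handled in the same way.

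\medskip

\noindent$\bullet$ \emph{Upper bounds.} Let
$$
\Psi(\eta):=\sqrt{U+1}\,(U-\eta)\left(1+\log\frac U{U-\eta}\right)^{1/2}.
$$
Then $\Psi'(0)<0$ and $\Psi\Psi''<-(U+1)/2$. Thus $\e+(x+x_0)^{-1/2}\Psi$ is a supersolution, and it lies above $\Om_{0,\e}$ at $x=0$ when $x_0>0$ is small. It follows that
\begin{equation}\label{upper}
\Om_\e\le\e+x^{-1/2}\Psi,\qquad0\le Z_\e\le\frac{\e+Cx^{-1/2}}x .
\end{equation}
For the second bound, let $N$ be the supremum of $\Om_\e$ on $[x/2,x]\times[0,U]$, and compare $Z_\e$ on this set with the function $x'\mapsto N/(2x'-x)$.

\medskip

\noindent$\bullet$ \emph{Lower bounds near the inlet.} Let $\eta_0\in[0,U)$ and $0<\lambda<\Om_0(\eta_0)$, and set
$$
\Phi:=\lambda+2(\eta-\eta_0)-k|\eta-\eta_0|^3-k'x .
$$
If $k$ is large and $\e$ is small, then $\Phi\le\Om_\e$ for $x=0$ and for $\eta=U$, and $|\eta-\eta_0|\le\eta$ on $\{\Phi>0\}$. So $\Phi$ is a subsolution for some large $k'$ independent of $\e$, and
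\begin{equation}\label{lower}
\Om_\e(x,\eta_0)\ge\lambda-k'x .
\end{equation}
Taking $\eta_0=0$ shows that $\liminf_{\e\to0}X_\e>0$.

\subsection{Passing to the limit}

By \eqref{upper} and concavity, along a subsequence we have $X_\e\to X_0\in(0,\infty]$ and $\Om_\e\to\Om$ locally uniformly in $(0,X_0)\times[0,U)$. The limit is concave in $\eta$, non-increasing in $x$, and satisfies \eqref{upper} with $\e=0$. Let $(0,x_*)$ be the interval on which $\tau:=\Om(\cdot,0)$ is positive. It is not empty, by \eqref{lower}. If $x_*<\infty$, then $\tau(x_*-)=0$. This follows from continuity when $x_*<X_0$, and from $\Om_\e(x,0)\le C(X_\e-x)$ when $x_*=X_0$.

For $x<x_*$ we have $\Om\ge\tau(1-\eta/U)>0$, so $\Om$ is a smooth solution in the interior. Near the wall, \eqref{upper} gives $|\partial_\eta^2\Om_\e|\le C(\eta+\e)$, locally uniformly in $x\in(0,x_*)$. Hence $\partial_\eta\Om$ is continuous up to $\eta=0$, and \eqref{crocco} holds. By \eqref{lower} and monotonicity, $\Om(x,\cdot)$ increases to $\Om_0$ as $x$ decreases to $0$. In case (LC) this convergence is uniform, by Dini's theorem.

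We next show that $x_*<\infty$. Fix $x_1\in(0,x_*)$. By concavity, the function
$$
\Phi(x,\eta):=\frac{\eta\,(U-\eta)}{2\sqrt{U(x-x_1+k)}}
$$
lies below $\Om$ at $x=x_1$ if $k$ is large. It vanishes at both endpoints and satisfies $\eta\,\partial_x\Phi<\Phi^2\partial_\eta^2\Phi$ for $0<\eta<U$. The comparison argument above gives $\Om\ge\Phi$ on $[x_1,x_*)$. Therefore
$$
\Theta(x):=\int_0^U\frac{\eta\,(U-\eta)}{\Om(x,\eta)}\,d\eta\le2U^{3/2}\sqrt{x-x_1+k}.
$$
On the other hand, Taylor's formula and the boundary conditions give $-\int_0^U(U-\eta)\partial_\eta^2\Om\,d\eta=U+\tau$. By \eqref{cons} and Tonelli's theorem, $\Theta(x)-\Theta(x_1)\ge U(x-x_1)$. Thus $x_*$ is finite. The bound $\Om\ge\Phi$ with $x_1=x_*/4$ is the lower bound stated in Proposition~\ref{prop.wp}.

It remains to return to the physical variables. Set $y(x,\eta):=\int_0^\eta d\eta'/\Om(x,\eta')$. Since $1/\Psi$ is not integrable at $U$, $y(x,\cdot)$ maps $[0,U)$ onto $[0,\infty)$. Let $u(x,\cdot)$ be its inverse, and let $v:=\partial_\eta\Om+\eta\,\partial_xy$, evaluated at $\eta=u$. By \eqref{upper}, $\partial_xy$ is continuous and is $O(\eta)$ at the wall. We have
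$$
\partial_yu=\Om,\qquad\partial_y^2u=\Om\,\partial_\eta\Om,\qquad\partial_xu=-\Om\,\partial_xy,
$$
and \eqref{cons} gives $\partial_\eta v=\partial_xy$. These identities show that $(u,v)$ is an attached solution to \eqref{eq1}-\eqref{eq2}. It satisfies the inlet condition because $\Om(0+,\cdot)=\Om_0$. Finally, since $\tau(x_*-)=0$, uniqueness implies that no attached solution with the same inlet condition exists beyond $x_*$. \qed

\end{document}
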